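\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ball}{\mathbb B}
\newcommand{\dd}{\mathsf d}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

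\title[Dihedral rigidity with fibres]{Gromov's dihedral rigidity conjecture with fibres of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the dihedral rigidity theorem to polyhedral manifolds that map to a convex polytope $P\subset\R^n$ with a fibre $N$ of any dimension. Under the usual assumptions on scalar curvature, mean curvature and dihedral angles, either the manifold is the Riemannian product of a closed Ricci-flat manifold and a convex polytope, or $N\times\T^n$ is bordant to a closed manifold of positive scalar curvature. There is no spin or orientability assumption, and no restriction on the dimension or on the polytope. Obstructions to positive scalar curvature on closed manifolds thereby become dihedral rigidity theorems.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Our starting point is the following conjecture of Gromov.

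\begin{conjecture}[\cite{Gr14}]\label{conj}
Suppose that a Riemannian metric on a compact convex polytope $P\subset\R^n$ has nonnegative scalar curvature, weakly mean convex faces, and dihedral angles no larger than the Euclidean ones. Then the metric is flat, and all three comparisons are equalities.
\end{conjecture}

Li \cite{Li} treated some classes of polytopes by minimal surfaces. Wang, Xie and Yu \cite{WXY,WX22} proved the conjecture by an index theory for polyhedral manifolds. Smooth approximation was used by Brendle \cite{Br} and Brendle--Wang \cite{BW} under extra assumptions on the angles, and by Bi \cite{Bi} in general. In \cite[Theorem 1.2]{WXY3}, Wang, Xie and Yu gave a self-contained proof in dimension three, in which $P$ is compared with any spin polyhedral manifold $M$ that maps to it with nonzero degree. The strongest form of this theorem that we know in the literature is due to Wang and Xie \cite{WX26}. It holds in all dimensions without the spin assumption, and shows that $M$ is a convex polytope. The same paper proves a sharp systolic inequality when $\dim M=\dim P+2$.

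In this paper $\dim M-\dim P$ is arbitrary. The degree is then replaced by the bordism class of a generic fibre $N$. Some condition on $N$ is needed, because $N\times P$ is not rigid when $N$ has positive scalar curvature. For a cube, Gromov's reflection argument \cite{Gr14} suggests that the relevant closed manifold is $N\times\T^n$. We show that this remains so for every convex polytope, although in general there is no reflection group.

\begin{theorem}\label{thm:main}
Let $P\subset\R^n$ be a compact convex polytope with nonempty interior. Let $(M,g)$ be a polyhedral manifold of dimension $m\geq\max\{n,2\}$, and let $f\colon M\to P$ be a polyhedral map with fibre $N$. Assume that
\begin{enumerate}[label=$(\arabic*)$]
\item $\Sc_g\geq0$,
\item $H_i\geq0$ on each codimension one face $F_i$, and
\item $\theta_{ij}(g)\leq f^*\theta_{ij}$ on each codimension two face $F_{ij}$.
\end{enumerate}
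Then at least one of the following holds.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item Equality holds in $(1)$--$(3)$, and $(M,g)$ is isometric to $N'\times Q$. Here $N'$ is a closed Ricci-flat manifold bordant to $N$, and $Q\subset\R^n$ is a convex polytope with the same facet normals as $P$.
\item $N\times\T^n$ is bordant, over $M\times\T^n$, to a closed manifold of positive scalar curvature.
\end{enumerate}
\end{theorem}

The terms are defined in Section \ref{sec:setup}. The manifold in (B) may be empty, and the bordism respects any orientation or spin structure of $M$. If $m=n$, $M$ is oriented and $\deg f\neq0$, then (B) would give a map of nonzero degree from a closed manifold of positive scalar curvature to $\T^n$. So (A) holds, which recovers \cite[Theorem 1.2]{WXY3} and \cite[Theorem 1.3]{WX26}. More generally, we have the following.

\begin{corollary}\label{cor:obstructions}
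Let $\Gamma=\pi_1(M)$. Under the assumptions of Theorem \ref{thm:main}, conclusion \textup{(A)} holds in each of the following cases.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $M$ is oriented and $[N]\neq0$ in $H_{m-n}(B\Gamma;\mathbb Q)$. In this case $g$ is flat.
\item $M$ is spin, and the Rosenberg index of $N\to B\Gamma$ in $KO_{m-n}(C^*\Gamma)$ is nonzero.
\item $M$ is oriented, $m\leq11$, and $[N]\in H_{m-n}(M;\Z)$ is not represented by a closed oriented manifold of positive scalar curvature.
\end{enumerate}
\end{corollary}

Case (i) uses the recent theorem of \cite{OA} on closed manifolds. The proof of Theorem \ref{thm:main} does not.

For a closed connected manifold $N$, call $N\times P$ \emph{dihedrally rigid} if (A) holds for every metric on $N\times P$ that satisfies (1)--(3) with respect to the projection.

\begin{corollary}\label{cor:product}
Suppose that $\dim N+n\geq5$ and that $N\times\T^n$ has no metric of positive scalar curvature. Then $N\times P$ is dihedrally rigid. Moreover, in each of the following two cases, $N\times P$ is dihedrally rigid if and only if $N$ has no metric of positive scalar curvature:
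\begin{enumerate}[label=\textup{(\alph*)}]
\item $N$ is simply connected and $\dim N\geq5$;
\item $N$ is orientable, $\dim N\neq4$, and $2\leq\dim N+n\leq11$.
\end{enumerate}
\end{corollary}

One would like this equivalence for every $N$ of dimension at least five. By the first part of the corollary, it would follow from Rosenberg's $S^1$-stability conjecture \cite[Conjecture 1.24]{Ro}, which concerns closed manifolds only. We do not prove that conjecture here.

The main step is a reduction theorem. It makes no assumption on the scalar curvature, and it keeps track of both curvature and distances.

\begin{theorem}\label{thm:reduction}
In the setting of Theorem \ref{thm:main}, assume only $(2)$ and $(3)$. For every $\eps>0$, the manifold $N\times\T^n$ is bordant over $M\times\T^n$ to a closed Riemannian manifold $W$ such that the map $\pi\colon W\to M$ is $1$-Lipschitz and
\[
-4\Delta_W+\Sc_W>\Sc_g\circ\pi-\eps
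\]
as quadratic forms.
\end{theorem}

The proof has four parts.

\textbf{(1).} In Section \ref{sec:potential} we replace the boundary conditions by a proper map $\Phi$ from the interior of $M$ to $\R^n$ that satisfies a pointwise inequality. This is a vector-valued version of the inequality for Gromov's $\mu$-bubbles \cite{Gr4}. Near the faces of codimension three we deform the model normals as in \cite{WXY,WXY3}, with a cutoff as in \cite{Bi,WX26}.

\textbf{(2).} In Section \ref{sec:graph} we stretch the metric by passing to a graph whose mean curvature is prescribed by one component of $\Phi$. The scalar curvature identity for such graphs goes back to Schoen and Yau \cite{SY81}. Graphs are used for similar purposes in \cite{OA,WZ}.

\textbf{(3).} In Section \ref{sec:band} we cut a band out of the stretched manifold along two $\mu$-bubbles. These may be singular, and the main technical point is to replace the band by a smooth one that can be doubled. Doubling once for each component of $\Phi$ gives $W$ in Section \ref{sec:reduction}.

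\textbf{(4).} In Section \ref{sec:rigidity} we treat the case of equality. As in \cite{WX26}, we vary the data and then solve a Neumann problem.

\section{Geometric setup}\label{sec:setup}

\subsection{Polyhedral manifolds and their fibres}

\begin{definition}\label{def:poly}
Let $(X,g)$ be a closed Riemannian $m$-manifold. A \emph{polyhedral manifold} is a compact connected subset $M\subset X$ whose boundary is a finite union of compact connected \emph{faces} $F_i$, with the following structure. Near each $F_i$ there is a smooth function $d_i$ whose gradient $\nu_i$ has unit length. For every $x\in\partial M$, with $I(x)=\{i:x\in F_i\}$, we require:
\begin{enumerate}[label=(\alph*)]
\item near $x$, we have $M=\{d_i\geq0\text{ for all }i\in I(x)\}$, and $F_i=M\cap\{d_i=0\}$ for $i\in I(x)$;
\item the vectors $\nu_i(x)$, $i\in I(x)$, are distinct, and they are the inner facet normals of a convex polyhedral cone with nonempty interior.
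\end{enumerate}
\end{definition}

Taking $X$ closed is no restriction, since we can double a neighbourhood of $M$. The definition includes the polyhedral manifolds of \cite{WXY3} with dihedral angles less than $\pi$; compare also \cite[Lemma 2.3]{WX26}. Any number of faces may meet at a point.

Locally $M$ is the epigraph of a maximum of finitely many smooth functions. Thus it is a Lipschitz domain with a local exterior ball condition. Likewise $F_i$ is a Lipschitz domain in $\{d_i=0\}$, and its mean curvature is $H_i=-\Delta d_i$. Let $F_{ij}$ be the set where $I(x)=\{i,j\}$, $i\neq j$. The dihedral angle there is given by $\cos\theta_{ij}=-\langle\nu_i,\nu_j\rangle$.

Let $\mathcal K$ be the set of points that lie on at least three faces. The vectors in (b) span extreme rays of a pointed cone, so any three of them are linearly independent. Hence $\mathcal K$ is covered by finitely many compact submanifolds with boundary of codimension three.

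A \emph{polyhedral map} is a continuous map $f\colon M\to P$ together with a choice, for each $i$, of a facet of $P$ that contains $f(F_i)$. Let $e_i\in\R^n$ be the inner unit normal of that facet, and put $f^*\theta_{ij}=\arccos(-\langle e_i,e_j\rangle)$. Condition (3) then reads
\begin{equation}\label{eq:angle}
\langle\nu_i,\nu_j\rangle\leq\langle e_i,e_j\rangle\quad\text{on }F_{ij}.
\end{equation}

\begin{definition}
A continuous map $\Psi\colon M\to\R^n$ is \emph{inward} if $\langle\Psi,e_i\rangle>0$ on each $F_i$. A \emph{fibre} of $f$ is the zero set $N$ of a smooth inward map that has $0$ as a regular value.
\end{definition}

For example, $p-f$ is inward for every interior point $p$ of $P$. A fibre is a closed submanifold of the interior $M^\circ$ with a trivialized normal bundle.

All our bordisms are bordisms of manifolds $V$ equipped with a map $\pi\colon V\to M$ and a stable isomorphism $TV\cong\pi^*TM$. For bordism \emph{over $M\times\T^n$} we require in addition a map to $\T^n$, which on $N\times\T^n$ is the projection. Inward maps form a convex set, so any two fibres are bordant. We fix a smooth inward map $\Psi$ that defines $N$.

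\subsection{Weighted scalar curvature}

For a smooth function $w$ on $(X,g)$, set
\[
S(g,w)=\Sc_g-2\Delta w-|\nabla w|^2,\qquad \dv_wZ=e^{-w}\dv(e^wZ),\qquad\Delta_w=\dv_w\nabla.
\]
The boundary of a domain with outer normal $\nu$ has weighted mean curvature $H_w=H+\partial_\nu w$. For $\phi>0$ we have
\begin{equation}\label{eq:weight}
S(g,w+2\log\phi)=S(g,w)-4\phi^{-1}\Delta_w\phi.
\end{equation}
If $X$ is closed and $S(g,w)>\sigma$, then $e^{w/2}$ is a positive strict supersolution of $-4\Delta+\Sc_g-\sigma$, so this operator is positive. When $\sigma=0$, it follows that $X$ carries a metric of positive scalar curvature. For $m\geq3$ this is because the conformal Laplacian is positive, and for $m=2$ it follows from the Gauss--Bonnet theorem.

For $\sigma\in C^\infty(M)$ and $\xi\in\R^n$, define a quadratic form on $H^1(M)$ by
\[
\mathcal Q_{g,\sigma,\xi}(\phi)=\int_M\big(4|\nabla\phi|^2+(\Sc_g-\sigma)\phi^2\big)+2\sum_i\int_{F_i}\big(H_i+\langle\xi,e_i\rangle\big)\phi^2.
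\]
The vector $\xi$ will be needed only for rigidity. Sections \ref{sec:potential}--\ref{sec:reduction} prove the following theorem. Theorem \ref{thm:reduction} is the case $\sigma=\Sc_g-\eps$, $\xi=0$.

\begin{theorem}\label{thm:spectral}
Assume that \eqref{eq:angle} holds and that $\mathcal Q_{g,\sigma,\xi}$ is positive definite. Then $N\times\T^n$ is bordant over $M\times\T^n$ to a closed weighted manifold $(W,g_W,w_W)$ such that $\pi\colon W\to M$ is $1$-Lipschitz and $S(g_W,w_W)>\sigma\circ\pi$.
\end{theorem}

\section{From dihedral angles to a potential}\label{sec:potential}

We write $\|\cdot\|_\tr$ for the sum of the singular values of a linear map. Near $\partial M$, put $e=\Psi/|\Psi|$. We first make \eqref{eq:angle} strict and extend it to all pairs of faces that meet.

\begin{lemma}\label{lem:normals}
Assume \eqref{eq:angle}. For every $\eps>0$ there are smooth maps $\tilde e_i$ from neighbourhoods of the $F_i$ to the unit sphere of $\R^n$ such that $\langle\tilde e_i,e\rangle>0$ on $F_i$,
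\[
\langle\tilde e_i,\tilde e_j\rangle>\langle\nu_i,\nu_j\rangle\quad\text{on }F_i\cap F_j\text{ for all }i\neq j,
\]
and $\int_{F_i}(|\tilde e_i-e_i|+\|d\tilde e_i\|_\tr)\phi^2\leq\eps\|\phi\|^2_{H^1(M)}$ for all $\phi$.
\end{lemma}

\begin{proof}
Let $e_i(t)$, $0\leq t\leq1$, be the shortest spherical geodesic from $e_i$ to $e$, at constant speed. By \cite[Lemma 6.2]{WXY3}, on $F_i\cap F_j$ we have $\langle e_i(t),e_j(t)\rangle>\langle e_i,e_j\rangle$ for $t>0$, unless $e_i=e_j$. Put
\[
\tilde e_i=e_i\big(\delta+(1-\delta)\chi\big),
\]
where $\delta>0$ is small and $\chi\colon X\to[0,1]$ is smooth and equal to $1$ near $\mathcal K$. Since $\langle\nu_i,\nu_j\rangle<1$, the pointwise inequalities hold. Since $e_i(0)$ is constant,
\[
|\tilde e_i-e_i|+\|d\tilde e_i\|_\tr\leq C(\delta+\chi+|d\chi|).
\]
If $\mathcal K$ is empty, take $\chi=0$. Otherwise let $r=\dist(\cdot,\mathcal K)$, and take a smoothed logarithmic cutoff with $\chi+|d\chi|\leq\delta/r$. The $W^{1,1}$ trace inequality, the $H^1$ extension theorem and Hardy's inequality in codimension three give
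\[
\int_{\partial M}\frac{\phi^2}r\leq C\int_M\Big(\frac{|\phi||\nabla\phi|}r+\frac{\phi^2}{r^2}\Big)\leq C\|\phi\|^2_{H^1(M)}.
\]
The lemma follows for small $\delta$.
\end{proof}

The next lemma turns an inequality of quadratic forms into pointwise inequalities. It requires no regularity theory at the corners.

\begin{lemma}\label{lem:HB}
Let $V\in C(M)$ and $b_i\in C(F_i)$. Suppose that the form
\[
\int_M(4|\nabla\phi|^2+V\phi^2)+2\sum_i\int_{F_i}b_i\phi^2
\]
is positive definite on $H^1(M)$. Then there is a smooth vector field $Y$ on $X$ such that $V-2\dv Y-|Y|^2>0$ on $M$ and $b_i>\langle Y,\nu_i\rangle$ on each $F_i$.
\end{lemma}

\begin{proof}
The expressions $V-2\dv Y-|Y|^2$ and $b_i-\langle Y,\nu_i\rangle$ are concave in $Y$. If the lemma fails, the Hahn--Banach theorem gives nonnegative measures $\mu$ on $M$ and $\mu_i$ on $F_i$, not all zero, such that
\[
c-2\ell(Y)-\int|Y|^2\,d\mu\leq0\quad\text{for all }Y,
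\]
where
\[
c=\int V\,d\mu+2\sum_i\int b_i\,d\mu_i,\qquad\ell(Y)=\int\dv Y\,d\mu+\sum_i\int\langle Y,\nu_i\rangle\,d\mu_i.
\]
Rescaling $Y$ shows that $c\leq0$ and $\ell(Y)^2\leq-c\int|Y|^2d\mu$. Hence the distributional gradient of $\mu$ on $X$ is $G\mu+\sum\nu_i\mu_i$, for some vector field $G$ with $\int|G|^2d\mu\leq-c$.

It follows that $\mu$ has a density $\phi^2\in BV(X)$, with $\phi\geq0$, and that $\nabla(\phi^2)=G\phi^2$ in $M^\circ$. Thus $\phi\in H^1(M)$ and $4\int_M|\nabla\phi|^2\leq-c$. The part of the gradient carried by $\partial M$ is
\[
\sum_i\nu_i\mu_i=\sum_i\nu_i\phi^2\,dA|_{F_i}.
\]
Pair this with a vector field that has positive inner product with every $\nu_i$ on $F_i$. We see that each $\mu_i$ is absolutely continuous with respect to area, and therefore $\mu_i=\phi^2dA|_{F_i}$. So $\phi\neq0$, and the value of the form at $\phi$ is $4\int|\nabla\phi|^2+c\leq0$. This is a contradiction.
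\end{proof}

\begin{proposition}\label{prop:potential}
Under the assumptions of Theorem \ref{thm:spectral}, there are constants $c,C>0$ and a smooth proper map $\Phi\colon M^\circ\to\R^n$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\langle\Phi,\Psi\rangle>0$ near $\partial M$, and $|d\Phi|\leq C(1+|\Phi|)^{3/2}$.
\item For each compact subset of $M^\circ$ there is $w\in C^\infty(X)$ such that, on that subset,
\[
S(g,w)+|\Phi|^2-2\|d\Phi\|_\tr\geq\sigma+c.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By Rellich's lemma and the compactness of the trace, $\mathcal Q_{g,\sigma,\xi}$ is coercive. So for small $\eps$ in Lemma \ref{lem:normals}, we can apply Lemma \ref{lem:HB} with
\[
V=\Sc_g-\sigma,\qquad b_i=H_i+\langle\xi,\tilde e_i\rangle-\|d\tilde e_i\|_\tr.
\]
Let $h\geq0$ be a smooth nonincreasing function on $(0,\infty)$, equal to $t^{-2}$ near $0$ and zero for $t\geq\delta$. Put $h_i=h(d_i)$ near $F_i$, and extend it by zero over $M^\circ$. Define
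\[
\tilde Y=Y+\sum_ih_i\nu_i,\qquad\Phi=\xi+\sum_ih_i\tilde e_i.
\]
We have $\|d\Phi\|_\tr\leq\sum(-h'(d_i)+h_i\|d\tilde e_i\|_\tr)$, so the terms containing $h'$ cancel in the following estimate:
\begin{align*}
V-2\dv\tilde Y-|\tilde Y|^2&+|\Phi|^2-2\|d\Phi\|_\tr\geq V-2\dv Y-|Y|^2\\
&+2\sum_ih_i\big(-\Delta d_i+\langle\xi,\tilde e_i\rangle-\|d\tilde e_i\|_\tr-\langle Y,\nu_i\rangle\big)\\
&+\sum_{i\neq j}h_ih_j\big(\langle\tilde e_i,\tilde e_j\rangle-\langle\nu_i,\nu_j\rangle\big).
\end{align*}
The coefficient of $h_i$ is positive on $F_i$, and that of $h_ih_j$ is positive on $F_i\cap F_j$. By compactness, both sums are nonnegative when $\delta$ is small. So the left side is at least some $c>0$.

For $\phi$ with compact support in $M^\circ$,
\[
\int\big(4|\nabla\phi|^2+(2\dv\tilde Y+|\tilde Y|^2)\phi^2\big)=\int|2\nabla\phi-\phi\tilde Y|^2\geq0.
\]
Let $\phi>0$ be the first Dirichlet eigenfunction of this form on a smooth relatively compact domain in $M^\circ$ that contains the given compact set. By \eqref{eq:weight}, any $w$ that equals $2\log\phi$ near that set satisfies (b).

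Finally, near $\partial M$ we have $\langle\Phi,e\rangle\geq C^{-1}\sum h_i-|\xi|$ and $|d\Phi|\leq C(1+\sum h_i)^{3/2}$. This gives properness and (a).
\end{proof}

\section{Graphs of prescribed mean curvature}\label{sec:graph}

In this section and the next, $(X,g,w)$ is an arbitrary closed weighted manifold of dimension $m\geq2$. Geodesic balls are denoted by $\ball_\rho(x)$.

\begin{lemma}\label{lem:graph}
For $h\in C^\infty(X)$ and $\tau>0$, there is a smooth solution $u$ of
\begin{equation}\label{eq:graph}
\dv_wZ=v-h,\qquad\text{where }v=\tau u,\quad Z=\nabla u/J,\quad J=\sqrt{1+|\nabla u|^2}.
\end{equation}
It has the following properties, with constants independent of $h$ and $\tau$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|v|\leq\max|h|$ and $|\nabla v|\leq\max|\nabla h|+C$.
\item If $\rho$ is less than the injectivity radius, then
\[
\inf_{\ball_\rho(x)}h-C_\rho\leq v(x)\leq\sup_{\ball_\rho(x)}h+C_\rho.
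\]
\item For $g'=g+du^2$ and $w'=w-\log J$,
\[
S(g',w')\geq S(g,w)+(h-v)^2-2Z(h).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be a solution. Its graph in $X\times\R$ has metric $g'$, unit normal $(-Z,1/J)$ and weighted mean curvature $h-v$. Let $A$ be its second fundamental form, let $\Delta'_w$ be the weighted Laplacian of $(g',w)$, and put $\Ric_w=\Ric-\nabla^2w$. The Jacobi equation for vertical translations and the Gauss equation give
\begin{align}
-J\Delta'_w(1/J)&=|A|^2+\Ric_w(Z,Z)+Z(v-h),\label{eq:jacobi}\\
S(g',w)&=S(g,w)-2\Ric_w(Z,Z)+(h-v)^2-|A|^2.\notag
\end{align}
Moreover $S(g',w')=S(g',w)-2J\Delta'_w(1/J)+|d\log J|^2_{g'}$ and $Z(v)=|Z||\nabla v|\geq0$. This proves (c).

The first bound in (a) is the maximum principle. At a maximum of $J$, equation \eqref{eq:jacobi} gives $Z(v)\leq Z(h)+C|Z|^2$, which is the second bound. Since $\tau>0$, the linearization of \eqref{eq:graph} is invertible. So the continuity method for $th$, $0\leq t\leq1$, produces a solution.

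For (b) we use the barrier of Concus and Finn \cite{CF}. Let $r=\dist(x,\cdot)$ and $\beta=\sqrt{\rho^2-r^2}$. The slope of $\beta$ is infinite on $\partial\ball_\rho(x)$, so $u-\beta$ attains its minimum over the closed ball at an interior point $x_1$. There
\[
v-h\geq-\dv_w(r\nabla r/\rho)\geq-C_\rho.
\]
Also $u(x)\geq u(x_1)+\beta(x)-\beta(x_1)\geq u(x_1)$. This is the lower bound, and the upper bound is symmetric.
\end{proof}

To apply (b) we need to make $h$ large in some places at a small cost.

\begin{lemma}\label{lem:ode}
Let $L,R,\eps>0$ satisfy
\begin{equation}\label{eq:LR}
\eps\,(R/6L)^2\exp(R^2/6L)>1.
\end{equation}
For every $A>0$ there is a smooth odd function $\zeta$ on $\R$ such that
\[
\zeta'\geq1,\qquad\zeta(R)\geq A,\qquad\zeta(s)^2-2L(\zeta'(s)-1)\geq s^2-\eps.
\]
\end{lemma}

\begin{proof}
Let $\chi\colon\R\to[0,1]$ be an even cutoff function equal to $1$ on $[-A,A]$. Put $\zeta=s+\eta$, where
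\[
2L\eta'=\chi(\eta)(\eps+2s\eta+\eta^2),\qquad\eta(0)=0.
\]
Only the inequality $\zeta(R)\geq A$ needs proof. Suppose that $\eta(R)<A$, so that $\chi(\eta)=1$ on $[0,R]$. Using the three terms on the right one after another, we get
\[
\eta(R/3)\geq\frac{\eps R}{6L},\qquad\eta(2R/3)\geq e^{R^2/6L}\eta(R/3),\qquad\frac1{\eta(2R/3)}\geq\frac R{6L}.
\]
This contradicts \eqref{eq:LR}.
\end{proof}

\section{An approximation theorem for singular bands}\label{sec:band}

In this section all volumes, areas and integrals carry the density $e^w$. Our goal is the following result.

\begin{proposition}\label{prop:band}
Let $\eps>0$, and let $h\in C^\infty(X)$ satisfy $h^2-2|\nabla h|\geq-\eps$. Let $\rho$ and $C_\rho$ be as in Lemma \ref{lem:graph}. Then there is $b\in C^\infty(X)$, with regular values $\pm1$, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\pm b(x)>1$ whenever $\pm h\geq C_\rho+1$ on $\ball_\rho(x)$;
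\item on the band $D=\{|b|\leq1\}$, every smooth $\phi$ satisfies
\[
\int_D(4|\nabla\phi|^2+3\eps\phi^2)+2\int_{\partial D}H_w\phi^2\geq0.
\]
\end{enumerate}
\end{proposition}

\subsection{Two lemmas on almost minimizers}

A set $E$ of finite perimeter is an \emph{almost minimizer} with constant $\Lambda$ if no modification inside a ball of radius $r\leq1/\Lambda$ lowers its perimeter by more than $\Lambda r^m$. Minimizers of $\int_{\partial E}\psi^2-\int_E\kappa$, with $\psi$ positive and Lipschitz and $\kappa$ bounded, are examples. We take the open representative whose boundary is the support of the perimeter measure.

We use the standard theory \cite{Ta,Ma}. Almost minimizers satisfy uniform density estimates. They form a compact class, in which $L^1$ convergence implies convergence of the perimeter measures, Hausdorff convergence of the boundaries, and $C^1$ convergence near regular points of the limit. The singular set is closed and has zero $(m-1)$-dimensional measure. A boundary point touched from either side by a ball is regular.

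\begin{lemma}\label{lem:nested}
There is $c_m>0$, depending only on $m$, with the following property. Let $B\subset E$ be almost minimizers with constant $\Lambda$, let $x\in E\setminus\overline B$, and let $r=\dist(x,\partial E)$. If $r$ is small enough, depending on $(X,g,w)$ and $\Lambda$, then
\[
\int_{\partial E\cap\ball_{2r}(x)}\min\{r,\dist(\cdot,B)\}\geq c_m|\ball_{10r}(x)|.
\]
\end{lemma}

\begin{proof}
By blowing up, it suffices to find a positive lower bound for the integral when $B\subset E$ minimize perimeter in $\R^m$, with $x=0\in E\setminus B$ and $r=1$. If there is none, compactness gives such a pair for which the integral vanishes. Then $\partial E\cap\ball_2(0)$ is nonempty and contained in $\partial B$. Entire minimizing boundaries are connected \cite[Theorem 1]{BG}, and nested connected minimizing boundaries that meet must coincide \cite{Si}. So $B=E$, which contradicts $0\in E\setminus B$.
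\end{proof}

The next lemma is a weighted version of a smoothing argument of Gromov \cite{GrPS}.

\begin{lemma}\label{lem:smooth}
Let $E$ be an almost minimizer whose regular boundary is smooth, with $H_w\geq c>0$. Then every compact subset of $E$ lies in the interior of a smooth compact domain $D\subset E$ with $H_w>0$ on $\partial D$.
\end{lemma}

\begin{proof}
Consider the following condition on a smooth function $\varphi$:
\begin{equation}\label{eq:concave}
\Delta_w\varphi-\nabla^2\varphi(\eta,\eta)<0\quad\text{for all unit vectors }\eta.
\end{equation}
It is open, and it is preserved by regularized minima. It implies $H_w>0$ on the boundary of every regular superlevel set.

Let $r=\dist(\cdot,\partial E)$, and let $U=\{x\in E:t\leq r\leq4t\}$ with $t$ small. For $x\in U$, a nearest point of $\partial E$ is regular. Bend $\partial E$ slightly outwards around that point, so that $x$ is not a focal point. The distance $r_x$ from the bent piece is smooth near $x$, and $r_x\geq r$ with equality at $x$. By the Riccati equation, at $x$ we have $\Delta_wr_x\leq-c/2$ and $\nabla^2r_x\leq C_tg$.

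Write $\eta=\cos\alpha\,\nabla r_x+\sin\alpha\,\eta'$, with $\eta'$ a unit vector orthogonal to $\nabla r_x$. For $\varphi=-e^{-Ar_x}$, the left side of \eqref{eq:concave} is a positive multiple of
\[
\cos^2\alpha\,\Delta_wr_x+\sin^2\alpha\,\big(\Delta_wr_x-\nabla^2r_x(\eta',\eta')-A\big).
\]
This is negative at $x$ for a large $A$ independent of $x$.

We now use Richberg's gluing \cite{Ri}. For small $\gamma$ and $\varrho$, the function
\[
\varphi_x=-e^{-Ar_x}+\gamma\big(\dist(x,\cdot)^2-\varrho^2/2\big)
\]
satisfies \eqref{eq:concave} on the closed ball of radius $\varrho$ about $x$, and is as close to $-e^{-Ar}$ there as we wish. It is smaller than $-e^{-Ar}$ near $x$, and larger on the boundary of the ball. Cover $U$ by finitely many of the sets $\{\varphi_x<-e^{-Ar}\}$. A regularized minimum of the corresponding functions is a smooth function $\varphi$ near $U$. It satisfies \eqref{eq:concave} and is close to $-e^{-Ar}$. Take
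\[
D=\{x\in E:r\geq3t\}\cup\{x\in U:\varphi\geq s\},
\]
where $s$ is a regular value close to $-e^{-2At}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:band}}

We first find a singular band that satisfies (b). Its mean curvature has no sign, so Lemma \ref{lem:smooth} does not apply to it. We therefore construct a superharmonic weight outside the band for which the band is strictly outward minimizing.

\medskip
\textbf{Step 1. A singular band.}
Let $\tau\to0$ in Lemma \ref{lem:graph}. Along a subsequence, $v_\tau$ converges uniformly to a Lipschitz function $v$, and $Z_\tau$ converges weakly to a vector field $Z$ with $|Z|\leq1$. Put $k=h-v$, so that $\dv_wZ=-k$. Since $|\nabla v_\tau|\leq Z_\tau(v_\tau)+\tau$, we have
\[
\int_X|\nabla v|\leq\lim\int_X(h-v_\tau)v_\tau=\int_Xkv=\int_XZ(v).
\]
Hence $Z(v)=|\nabla v|$ almost everywhere. For a set $E$ of finite perimeter and a Lipschitz function $\varphi\geq0$, the divergence theorem for $Z_\tau$ gives
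\begin{equation}\label{eq:calZ}
\int_{\partial E}\varphi\geq-\int_E\dv_w(\varphi Z).
\end{equation}
By the coarea formula, equality holds for $\varphi=1$ and $E=\{v>s\}$, for almost every $s$. Applying \eqref{eq:calZ} to $C\pm\varphi$, we see that for these sets equality holds for all Lipschitz $\varphi$.

Choose two such values $s_1<0<s_2$, and let $B=\{v>s_1\}\setminus\{v>s_2\}$. We take them so small that $|v|\leq1/2$ and $k^2\geq h^2-\eps$ on $B$. Let $\vartheta\colon X\to[-1,1]$ be smooth, equal to $-1$ near $\{v=s_1\}$ and to $1$ near $\{v=s_2\}$. Put $T=\vartheta Z$ and $a=\dv_wT$. The function $a$ is bounded, and $a=-\vartheta k$ near $\partial B$. For Lipschitz $\varphi\geq0$ we obtain
\begin{equation}\label{eq:cal}
\int_{\partial E}\varphi\geq\int_E\dv_w(\varphi T),\quad\text{with equality for }E=B.
\end{equation}
In particular $B$ minimizes $|\partial E|-\int_Ea$, and so it is an almost minimizer. Its regular boundary has $H_w=a=\pm(h-s_j)$, and is therefore smooth. Let $\mathcal S$ be its singular set.

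The case of equality in \eqref{eq:calZ}, applied to $k\phi^2$, gives
\[
\int_{\partial B}a\phi^2=-\int_B\dv_w(k\phi^2Z)=\int_B\big((k^2-Z(k))\phi^2-2k\phi Z(\phi)\big).
\]
Since $Z(k)\leq|\nabla h|$, every $\phi\in C^\infty(X)$ satisfies
\begin{equation}\label{eq:robinB}
\int_B4|\nabla\phi|^2+2\int_{\partial B}a\phi^2\geq\int_B(k^2-2|\nabla h|)\phi^2\geq-2\eps\int_B\phi^2.
\end{equation}
If $\partial B$ is empty, we take $D=B$ and go directly to the last paragraph of the proof.

\medskip
\textbf{Step 2. Gaining room near the singular set.}
By \eqref{eq:cal}, we have $\int_{\partial B}\varphi\leq C\int_B(|\nabla\varphi|+\varphi)$ for $\varphi\geq0$. Together with \eqref{eq:robinB}, this gives
\[
\int_B(4|\nabla\phi|^2+3\eps\phi^2)+2\int_{\partial B}a\phi^2\geq c\|\phi\|^2_{H^1(B)}
\]
for some $c>0$. The Sobolev inequality for $\phi^21_B\in BV(X)$ gives $\|\phi\|_{L^{2m/(m-1)}(B)}\leq C\|\phi\|_{H^1(B)}$. Taking $\varphi=|\phi|^p$ with $p=(2m-1)/(m-1)>2$, we deduce that $\|\phi\|_{L^p(\partial B)}\leq C\|\phi\|_{H^1(B)}$.

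The set $\mathcal S$ is closed and has zero area. So we can choose $\lambda\in C^\infty(X)$ with
\begin{equation}\label{eq:lambda}
\lambda+a>0\ \text{ on }\partial B,\qquad c_m\lambda>\max_{\partial B}|a|\ \text{ on }\mathcal S,
\end{equation}
and with $\lambda+a$ arbitrarily small in $L^{p/(p-2)}(\partial B)$. By H\"older's inequality we can then arrange that
\begin{equation}\label{eq:trace}
2\int_{\partial B}\lambda\phi^2\leq\int_B(4|\nabla\phi|^2+3\eps\phi^2).
\end{equation}

\medskip
\textbf{Step 3. A superharmonic weight outside the band.}
For a small $\delta>0$, let $\dd=\min\{\delta,\dist(\cdot,B)\}$. A point of $\partial B$ that is nearest to a point outside $\overline B$ is regular, and $H_w$ is bounded on the regular set. The usual comparison arguments therefore give two facts. First, $\Delta_w\dd\leq C$ on $\{0<\dd<\delta\}$ in the sense of distributions. Second, the Jacobian of the normal exponential map is at most $1+Ct$ along minimizing segments of length $t$, whence
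\begin{equation}\label{eq:minkowski}
\lim_{t\to0}\frac1t\int_{\{0<\dd<t\}}\varphi=\int_{\partial B}\varphi\quad\text{for continuous }\varphi.
\end{equation}
Put
\[
\psi=1+\tfrac12\lambda\dd-K\dd^2.
\]
On $\{0<\dd<\delta\}$ we have
\[
\Delta_w\psi=(\tfrac12\lambda-2K\dd)\Delta_w\dd+\langle\nabla\lambda,\nabla\dd\rangle+\tfrac12\dd\,\Delta_w\lambda-2K.
\]
On a fixed neighbourhood of $\mathcal S$, the coefficient of $\Delta_w\dd$ is positive when $K\delta$ is small. Outside this neighbourhood, $\Delta_w\dd$ is bounded when $\delta$ is small. Choosing first $K$ large and then $\delta$ small, we obtain a positive Lipschitz function $\psi$ on $X$ with
\[
\psi=1\text{ on }B,\qquad\Delta_w\psi\leq-1\text{ on }\{0<\dd<\delta\}.
\]
We also take $\delta$ so small that $|v|<1$ on $\{\dd<\delta\}$.

\medskip
\textbf{Step 4. Outward minimality.}

\begin{claim}\label{claim}
There is $\kappa\in C^\infty(X)$, positive on $\overline B$, such that $B$ is the only minimizer of
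\[
\mathcal F(E)=\int_{\partial E}\psi^2-\int_E\kappa
\]
among the sets $E\supset B$.
\end{claim}

\begin{proof}
Fix $\Lambda>\|\dv_w(\psi^2T)\|_\infty$. For large $j$, choose a smooth function $\kappa_j$ with values in $[-\Lambda,1/j]$, positive on $\overline B$ and equal to $-\Lambda$ on $\{\dd\geq1/j\}$. Suppose that each of the corresponding functionals $\mathcal F_j$ has a minimizer $E_j\supset B$ with $V_j=|E_j\setminus B|>0$.

By \eqref{eq:cal}, we have $\int_{E_j\setminus B}(\dv_w(\psi^2T)-\kappa_j)\leq0$, and hence $V_j\to0$. For any set $E$, inequality \eqref{eq:cal} and the submodularity of perimeter give
\[
\int_{\partial(E\cup B)}\psi^2-\int_{\partial E}\psi^2\leq\int_{\partial B}\psi^2-\int_{\partial(E\cap B)}\psi^2\leq\Lambda|B\setminus E|.
\]
Comparing $E_j$ with $E\cup B$, we see that the $E_j$ are almost minimizers with a uniform constant. Thus $\partial E_j\to\partial B$ in the Hausdorff sense, and in $C^1$ away from $\mathcal S$.

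Define measures by
\[
\int\varphi\,d\mu_j=\frac1{V_j}\int_{E_j\setminus B}\varphi,\qquad\int\varphi\,d\mu'_j=\frac1{V_j}\int_{\partial E_j}\varphi\,\dd.
\]
We have $\mathcal F_j(E_j)\leq\mathcal F_j(B)$ and $\psi^2\geq1+(\lambda-2K\dd)\dd$. Also $|\partial E_j|\geq|\partial B|+\int_{E_j\setminus B}a$ by \eqref{eq:cal}. Therefore
\begin{equation}\label{eq:measures}
\int(\lambda-2K\dd)\,d\mu'_j+\int a\,d\mu_j\leq\frac1j.
\end{equation}
A subsequence of the $\mu_j$ converges to a probability measure $\mu$ on $\partial B$. Over a compact part of $\partial B\setminus\mathcal S$, the boundary $\partial E_j$ is the graph of a function $t_j\geq0$ that tends to $0$ in $C^1$. There both $\mu_j$ and $\mu'_j$ project to $(1+o(1))t_j\,dA/V_j$. Since $\lambda>0$ near $\mathcal S$, inequality \eqref{eq:measures} now bounds the total mass of $\mu'_j$. So we may assume that $\mu'_j\to\mu'$, where $\mu'=\mu$ off $\mathcal S$.

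Let $O\Subset O'$ be neighbourhoods of $\mathcal S$. Apply the Vitali covering lemma to the balls $\ball_{2r}(x)$, where $x\in O\cap E_j\setminus\overline B$ and $r=\dist(x,\partial E_j)$. These radii tend to zero uniformly. Lemma \ref{lem:nested} then gives $\mu'_j(O')\geq c_m\mu_j(O)$ for large $j$. Hence $\mu'(\mathcal S)\geq c_m\mu(\mathcal S)$. By \eqref{eq:lambda} we get $\int\lambda\,d\mu'+\int a\,d\mu>0$, which contradicts \eqref{eq:measures}.
\end{proof}

Fix $\delta'\in(0,\delta)$ such that $\kappa>0$ on $\{\dd\leq\delta'\}$.

\medskip
\textbf{Step 5. Moving away from the singular boundary.}
For small $s$, the functions $\tilde\psi=e^{s\Delta_w}\psi$ are smooth and uniformly Lipschitz. As $s\to0$ they converge uniformly to $\psi$, and on any compact subset of $\{0<\dd<\delta\}$ they eventually satisfy $\Delta_w\tilde\psi\leq-1/2$.

Let $t>0$ be small. Choose a smooth $\chi\colon X\to[-1,1]$, equal to $1$ on $\{\dd\leq t/4\}$ and to $-1$ on $\{\dd\geq t/2\}$. Choose $\gamma\in(0,t)$, and then $s$, so small that $(1-\gamma)\tilde\psi<\psi<(1+\gamma)\tilde\psi$ and that $(1+\gamma\chi)\tilde\psi$ is $\Delta_w$-superharmonic on $\{t/8\leq\dd\leq\delta'\}$. Then
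\[
\hat\psi=\min\{\psi,(1+\gamma\chi)\tilde\psi\}
\]
is superharmonic on $\{0<\dd<\delta'\}$. It equals $\psi$ on $\{\dd\leq t/4\}$, and $(1-\gamma)\tilde\psi$ on $\{\dd\geq t/2\}$.

Choose a smooth $\tilde\kappa\geq\kappa$ that equals $\kappa$ on $\{\dd\geq t\}$ and exceeds $C/t$ on $\{\dd\leq3t/4\}$, where $C$ is large. Let $E_t$ minimize $\int_{\partial E}\tilde\psi^2-\int_E\tilde\kappa$ among all sets. Adding a ball $\ball$ of radius $3t/4$ to a set $E$ increases $\int_{\partial E}\tilde\psi^2$ by at most $C|\ball\setminus E|/t$, as one sees by calibrating $\ball$ with a radial vector field. Therefore $E_t\supset\{\dd<3t/4\}$.

Now compare $E_t$ with $B_t=\{\dd<t\}$. Since $\tilde\kappa-\kappa$ is nonnegative and vanishes outside $B_t$,
\[
\int_{\partial E_t}\tilde\psi^2-\int_{E_t}\kappa\leq\int_{\partial B_t}\tilde\psi^2-\int_{B_t}\kappa.
\]
By \eqref{eq:minkowski} and the coarea formula, the right side is at most $\mathcal F(B)+o(1)$ along some sequence $t\to0$. By Claim \ref{claim}, $E_t\to B$ in $L^1$ along this sequence. The density estimates for $E_t$ are uniform on $\{\dd>\delta'/4\}$. So we can fix $t$ with $E_t\subset\{\dd<\delta'/2\}$.

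The regular part of $\partial E_t$ satisfies $H_{w+2\log\tilde\psi}=\tilde\kappa/\tilde\psi^2$, which has a positive lower bound. Lemma \ref{lem:smooth} gives a smooth compact domain $D\subset E_t$ that contains $\{\dd\leq t/2\}$ in its interior and satisfies
\begin{equation}\label{eq:HD}
H_w+2\partial_\nu\log\hat\psi>0\quad\text{on }\partial D.
\end{equation}

\medskip
\textbf{Conclusion.}
Test the inequality $\Delta_w\hat\psi\leq0$ on $D\setminus\overline B$ with $\min\{1,\dd/r\}\,\phi^2/\hat\psi$, and let $r\to0$. By \eqref{eq:minkowski},
\[
\int_{\partial D}\phi^2\partial_\nu\log\hat\psi-\frac12\int_{\partial B}\lambda\phi^2\leq\int_{D\setminus B}\big\langle\nabla\hat\psi,\nabla(\phi^2/\hat\psi)\big\rangle\leq\int_{D\setminus B}|\nabla\phi|^2.
\]
Together with \eqref{eq:HD} and \eqref{eq:trace}, this proves (b).

Finally, $\{v=0\}$ lies in the interior of $D$, and $|v|<1$ on $D$. Choose $b$ with regular values $\pm1$ such that $D=\{|b|\leq1\}$ and $b$ has the sign of $v$ outside $D$. Then (a) follows from Lemma \ref{lem:graph}(b). \qed

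\section{A reduction theorem for manifolds with polyhedral boundary}\label{sec:reduction}

\subsection{Doubling in one direction}

The following proposition takes the place of one step of dimension descent. It gives the usual estimate for a $\mu$-bubble, but on a smooth closed manifold of the original dimension.

\begin{proposition}\label{prop:double}
Let $(X,g,w)$ be closed, let $y\in C^\infty(X)$, and let $L,R,\eps$ satisfy \eqref{eq:LR}. Then there are a function $b\in C^\infty(X)$ with regular values $\pm1$, a vector field $Z$ on $X$, and a metric $\hat g$ and weight $\hat w$ on
\[
\hat X=\{(x,s)\in X\times\R:b(x)^2+s^2=1\}
\]
with the following properties. Here $\pi\colon\hat X\to X$ is the projection.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\pm b>1$ on $\{\pm y\geq2R\}$.
\item $|\pi^*\alpha|^2_{\hat g}+\alpha(Z)^2\leq|\alpha|_g^2$ for every covector $\alpha$ at a point of $\pi(\hat X)$.
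\item $S(\hat g,\hat w)\geq\big(S(g,w)+y^2-2Z(y)\big)\circ\pi-2\eps$ over the set $\{|dy|\leq L\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a small $\rho$ such that $\pm y\geq R$ on $\ball_\rho(x)$ whenever $\pm y(x)\geq2R$. Take $\zeta$ from Lemma \ref{lem:ode} with $A=C_\rho+2$, and put $h=\zeta(y)$. Fix $\delta\in(0,1)$ with $8\delta\max|h|\leq\eps$, and put $\eps'=\eps/20$. Choose $\tau\leq\eps'/2$ so small that \eqref{eq:LR} holds with $(\tau,\delta,\eps')$ in place of $(L,R,\eps)$.

Apply Lemma \ref{lem:graph}. Then $\pm v\geq2$ on $\{\pm y\geq2R\}$, and
\begin{equation}\label{eq:inverse}
|\alpha|^2_{g'}=|\alpha|_g^2-\alpha(Z)^2,\qquad|dv|_{g'}\leq\tau.
\end{equation}
At points where $|v|\leq2\delta$ and $|dy|\leq L$,
\begin{equation}\label{eq:Sgraph}
S(g',w')\geq S(g,w)+h^2-2Z(h)-\tfrac12\eps\geq S(g,w)+y^2-2Z(y)-\tfrac32\eps.
\end{equation}

Take a function $\zeta_1$ from Lemma \ref{lem:ode} for $(\tau,\delta,\eps')$. Then $h_1=\zeta_1(v)$ satisfies $h_1^2-2|dh_1|_{g'}\geq-2\eps'$, and we can make $\pm h_1$ as large as we wish on $\{\pm v\geq\delta\}$. So Proposition \ref{prop:band}, applied to $(X,g',w')$ and $h_1$, gives $b$ with $\pm b>1$ on $\{\pm v\geq2\delta\}$. This implies (a), and $D=\{|b|\leq1\}\subset\{|v|<2\delta\}$.

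On each component of $D$, let $\phi>0$ be the first eigenfunction of $-4\Delta_{w'}$ with the boundary condition $2\partial_\nu\phi+H_{w'}\phi=0$. For $w''=w'+2\log\phi$, Proposition \ref{prop:band}(b) and \eqref{eq:weight} give
\[
S(g',w'')\geq S(g',w')-6\eps'\ \text{ on }D,\qquad H_{w''}=0\ \text{ on }\partial D.
\]

It remains to smooth the double of $D$, as in \cite{Mi}. Near $\partial D$, write $g'=dt^2+g_t$ and $w''=w_t$, where $t$ is the distance to the boundary. Let $\beta_0$ be smooth, even and convex, with $\beta_0''(0)>0$ and $\beta_0(t)=|t|$ for $|t|\geq1$. Put $\beta(t)=\gamma\beta_0(t/\gamma)$. Near the seam of the double, use
\[
\hat g=dt^2+g_{\beta(t)},\qquad w_*=w_{\beta(t)},\qquad\pi(z,t)=(z,\beta(t)).
\]
Since $|\beta'|\leq1$, we have $\pi^*g'\leq\hat g$. With \eqref{eq:inverse}, this gives (b).

On $\{|t|\leq\gamma\}$ we have
\[
S(\hat g,w_*)=-\beta''(t)\,\big(\tr_{g_r}\partial_rg_r+2\partial_rw_r\big)\big|_{r=\beta(t)}+O(1).
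\]
The bracket equals $-2H_{w''}=0$ at $r=0$, and $\beta''=O(1/\gamma)$. Hence $V=S(\hat g,w_*)-S(g',w'')\circ\pi$ is uniformly bounded, and it is supported in $\{|t|\leq\gamma\}$. The Sobolev constants are uniform in $\gamma$. So for small $\gamma$, the first eigenvalue of $-4\Delta_{w_*}+V$ is at least $-\eps'$ on each component. By \eqref{eq:weight} there is a weight $\hat w$ with $S(\hat g,\hat w)\geq S(g',w'')\circ\pi-\eps'$. With \eqref{eq:Sgraph}, this gives (c).

The map $\pi$ folds the double onto $D\setminus\{t<\beta(0)\}$. Change $b$ near $\partial D$ so that $\{|b|\leq1\}$ is this slightly smaller band. Since $\beta''(0)>0$, the map $(\pi,\pm\sqrt{1-b^2\circ\pi})$ is a diffeomorphism from the double to $\hat X$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:spectral}}

Take $\Phi=(\Phi_1,\dots,\Phi_n)$ and $c$ from Proposition \ref{prop:potential}, and let $\eps=c/(4n)$. For large $R$, the set
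\[
U=\{x\in M^\circ:\max_l|\Phi_l(x)|<3R\}
\]
is relatively compact in $M^\circ$, and $\langle\Phi,\Psi\rangle>0$ outside $U$. On $\overline U$ we have $|d\Phi|\leq L:=CR^{3/2}$. Fix $R$ so large that \eqref{eq:LR} holds. Choose $w$ for the compact set $\overline U$, and extend $\Phi$ smoothly from a neighbourhood of $\overline U$ to $X$.

Starting with $X_0=X$, apply Proposition \ref{prop:double} $n$ times. At step $l$, take for $y$ the pullback of $\Phi_l$ to $X_{l-1}$. This gives functions $b_l$, vector fields $Z_l$, and closed manifolds $X_l\subset X\times\R^l$. All the projections are $1$-Lipschitz, so the bound $|dy|\leq L$ persists over $\overline U$. By (a), no point of $X_n$ lies over $\partial U$. Hence the part $W$ of $X_n$ that lies over $U$ is a closed manifold.

Consider a point of $W$ over $x$, and push the vectors $Z_1,\dots,Z_n$ forward to $T_xM$. By (b), we have $\sum_l\alpha(Z_l)^2\leq|\alpha|^2$ for all $\alpha\in T^*_xM$. So these vectors are the columns of a linear map $\R^n\to T_xM$ of norm at most one, and $\sum_lZ_l(\Phi_l)\leq\|d\Phi\|_\tr$. By (c),
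\[
S(g_W,w_W)\geq\big(S(g,w)+|\Phi|^2-2\|d\Phi\|_\tr\big)\circ\pi-2n\eps>\sigma\circ\pi.
\]

It remains to identify the bordism class of $W$. Extend $b_l$ to $X\times\R^{l-1}$, keeping the property that $\pm b_l>1$ where $\pm\Phi_l\geq2R$. Define
\[
G\colon\overline U\times\R^n\to\mathbb C^n,\qquad G_l(x,s)=b_l(x,s_1,\dots,s_{l-1})+\sqrt{-1}\,s_l.
\]
This map is transverse to $\T^n\subset\mathbb C^n$, and $W=G^{-1}(\T^n)$. Deform the real part of $G$ linearly to $\Lambda\Phi$, and then to $\Lambda\Psi$, where $\Lambda$ is large. Throughout the deformation, at each point over $\partial U$ some component of the real part has modulus greater than $1$. So the preimage of $\T^n$ stays in a compact subset of $U\times\R^n$.

By transversality, we obtain a normally framed bordism in $U\times\R^n\times[0,1]$, with a map to $\T^n$, from $W$ to
\[
\{(x,s):\Lambda^2\Psi_l(x)^2+s_l^2=1\text{ for all }l\}.
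\]
A tubular neighbourhood of $N$ is a product in which $\Psi$ is the second projection. So for large $\Lambda$ the last manifold is $N\times\T^n$, and its map to $M\times\T^n$ is homotopic to the inclusion. \qed

\section{Rigidity and its consequences}\label{sec:rigidity}

\subsection{A Bochner formula with corners}

\begin{lemma}\label{lem:bochner}
Suppose that $M$ is Ricci-flat and that its faces are totally geodesic. Let $u\in H^1(M)$ be a weak solution of $\Delta u=0$ with $\partial_{\nu_i}u=c_i$ on $F_i$, where the $c_i$ are constants. Then $u\in H^2(M)$, and
\begin{equation}\label{eq:bochner}
\int_M|\nabla^2u|^2=-\sum_{i\neq j}\int_{F_{ij}}\frac{c_ic_j-\langle\nu_i,\nu_j\rangle c_i^2}{\sin\theta_{ij}},
\end{equation}
where the sum is over ordered pairs.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the affine space of $H^1$ vector fields with $\langle V,\nu_i\rangle=c_i$ on each $F_i$. We first construct one such field. Near a point outside $\mathcal K$ there is a smooth one. Near $x\in\mathcal K$, choose smooth fields $V_{ij}$ that satisfy the conditions on $F_i$ and $F_j$, for $i<j$ in $I(x)$, and take
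\[
\frac{\sum p_{ij}V_{ij}}{\sum p_{ij}},\qquad p_{ij}=\prod_{l\in I(x)\setminus\{i,j\}}d_l.
\]
This field is bounded, is smooth off $\mathcal K$, and has the required boundary values. Its derivative is $O(1/r)$, where $r$ is the third smallest of the $d_l$. Since any three of the $\nu_l$ are independent, $1/r\in L^2$. A partition of unity now gives a bounded $V_0\in\mathcal V$ that is smooth off $\mathcal K$.

We claim that for every $V\in\mathcal V$, the integral
\[
\int_M\big(\tr(\nabla V\circ\nabla V)-(\dv V)^2\big)
\]
equals the right side of \eqref{eq:bochner}. The intersections $F_i\cap F_j$ have zero capacity. By density, we may therefore assume that $V-V_0$ is smooth and vanishes near them. Since $\Ric=0$, the integrand is the divergence of $\nabla_VV-(\dv V)V$. Since $F_i$ is totally geodesic, the outward flux of this field through $F_i$ has density $c_i\dv_{F_i}V^\top$. The inner conormal of $F_i$ along $F_{ij}$ is $(\nu_j-\langle\nu_i,\nu_j\rangle\nu_i)/\sin\theta_{ij}$. So two applications of the divergence theorem give the claim.

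To justify them, cut off in a $\delta$-neighbourhood of $\mathcal K$. This neighbourhood has volume $O(\delta^3)$ and meets the faces in area $O(\delta^2)$, so the errors tend to zero with $\delta$.

Finally, $\nabla u-V_0$ has zero normal component, and its divergence and exterior derivative lie in $L^2$. On a Lipschitz domain with a local exterior ball condition, every such $L^2$ field lies in $H^1$ \cite[Proposition 3.1 and Theorem 4.1]{MTV}. So we may take $V=\nabla u$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that (B) fails. Then every facet of $P$ is assigned to some $F_i$. Otherwise, for a point $p$ just outside the middle of an unassigned facet, the map $p-f$ would be inward and nowhere zero, and $N$ would be bordant to the empty set.

\medskip
\textbf{Step 1. First variations.}
Let $\lambda_1(\tilde g,\xi)$ be the lowest eigenvalue of $\mathcal Q_{\tilde g,0,\xi}$. By Theorem \ref{thm:spectral}, we have $\lambda_1(\tilde g,\xi)\leq0$ whenever $\tilde g$ satisfies \eqref{eq:angle}. So (1) and (2) imply that $\Sc_g=0$ and $H_i=0$.

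Thus $\lambda_1(g,0)=0$ is a simple eigenvalue with constant eigenfunction. It is a maximum under variations of $\xi$, and under variations of $g$ that vanish near all the intersections $F_i\cap F_j$. The first variation of the Einstein--Hilbert action with boundary term gives
\[
0=\operatorname{vol}(M)\,\dot\lambda_1=-\int_M\langle\Ric,\dot g\rangle-\sum_i\int_{F_i}\langle A_i,\dot g\rangle+2\sum_i|F_i|\langle\dot\xi,e_i\rangle,
\]
where $A_i$ is the second fundamental form of $F_i$. Hence
\[
\Ric=0,\qquad A_i=0,\qquad\sum_i|F_i|e_i=0.
\]

\medskip
\textbf{Step 2. Parallel vector fields.}
By the last identity, there is a harmonic map $u\colon M\to\R^n$ with $\partial_{\nu_i}u=e_i$ on $F_i$. Summing \eqref{eq:bochner} over its components, we get
\[
\int_M|\nabla^2u|^2+\sum_{i\neq j}\int_{F_{ij}}\frac{\langle e_i,e_j\rangle-\langle\nu_i,\nu_j\rangle}{\sin\theta_{ij}}=0.
\]
So equality holds in \eqref{eq:angle}, and $\nabla^2u=0$. In particular $u$ is smooth up to the boundary.

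Put $\ell_i=\langle u,e_i\rangle$. Its gradient along $F_i$ is the parallel field $\nabla\ell_i-\nu_i$, which is orthogonal to $\nu_j$ on $F_{ij}$. Thus $\ell_i|_{F_i}$ is harmonic with zero Neumann data, and so it equals a constant $a_i$. It follows that $\nabla\ell_i=\nu_i$ on $F_i$. The constant matrix $du\,du^*$ therefore fixes every $e_i$. These vectors span $\R^n$, so the parallel fields $\nabla u_1,\dots,\nabla u_n$ are orthonormal.

\medskip
\textbf{Step 3. Splitting.}
Let $x\in F_i$. By Definition \ref{def:poly}(b), some direction at $x$ decreases $d_i$ and increases $d_j$ for all other $j\in I(x)$. Hence each $z\in M$ near $x$ lies within distance $Cd_i(z)$ of $F_i$, and
\[
\ell_i(z)-a_i=d_i(z)+O(d_i(z)^2).
\]
So near $x$ we have $\ell_i\geq a_i$ on $M$, with equality exactly on $F_i$. Extend $u$ to a submersion near $x$. The set $\{\ell_j>a_j\text{ for all }j\in I(x)\}$ is convex in coordinates adapted to $u$. It meets $M$ and misses $\partial M$. Therefore, near $x$,
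\begin{equation}\label{eq:local}
M=\{\ell_j\geq a_j\text{ for all }j\in I(x)\}.
\end{equation}
Using the flows of the fields $\nabla u_l$, we conclude that $M$ is locally the Riemannian product of a level set of $u$ and a convex subset of $\R^n$.

In particular, $u$ is affine along shortest paths in $M$. Considering the shortest paths that start on $F_i$, we find that $\ell_i\geq a_i$ on all of $M$, with equality exactly on $F_i$. So $u$ maps $M$ into the polytope
\[
Q=\{q\in\R^n:\langle q,e_i\rangle\geq a_i\text{ for all }i\}.
\]
By \eqref{eq:local}, horizontal lifts of segments in $Q$ do not leave $M$. Fix $q\in u(M^\circ)$ and put $N'=u^{-1}(q)$. Lifting the segments that start at $q$ gives an isometry $N'\times Q\to M$. The closed manifold $N'$ is Ricci-flat, and the facet normals of $Q$ are the $e_i$. Finally $q-u$ is inward, so $N'$ is a fibre of $f$. This proves (A).
\end{proof}

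\subsection{Proofs of the corollaries}

We shall use Schoen--Yau descent \cite{SY79} in the following form. In a closed oriented manifold of positive scalar curvature and of dimension between $3$ and $11$, every integral homology class of codimension one contains a smooth embedded hypersurface that admits positive scalar curvature. In dimensions above seven this uses the generic regularity theorem of \cite{CMSW}.

\begin{proof}[Proof of Corollary \ref{cor:obstructions}]
Suppose that there is a manifold $W$ as in (B).

In case (i), $W$ represents the nonzero class $[N]\times[\T^n]$ in $H_m(B(\Gamma\times\Z^n);\mathbb Q)$. But the fundamental class of a closed oriented manifold of positive scalar curvature vanishes in the rational homology of its fundamental group \cite[Theorem 1.1]{OA}. So (A) holds. By the Cheeger--Gromoll theorem, the universal cover of $N'$ is the product of a Euclidean space and a compact manifold. Since $N'$ is rationally essential, the compact factor is a point, and $g$ is flat.

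In case (ii), $W$ is spin, and its Rosenberg index in $KO_m(C^*(\Gamma\times\Z^n))$ equals that of $N\times\T^n$. The latter is nonzero, because taking the product with a circle is split injective on these groups. But the index vanishes in positive scalar curvature; see \cite{Ro}.

In case (iii), apply descent $n$ times to $W$, using the classes pulled back from $H^1(\T^n;\Z)$. This gives a representative of $[N]$ with positive scalar curvature. If $m-n\leq1$, the descent reaches a union of two-spheres and shows that $[N]=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:product}]
We use the bordism form of the Gromov--Lawson surgery theorem \cite{GL,EF}. Let $V$ be a bordism from a closed connected manifold $N_0$ of dimension at least five to a manifold of positive scalar curvature. Suppose that there is a retraction $r\colon V\to N_0$ with $TV\cong r^*TN_0$ stably. Then $N_0$ admits positive scalar curvature.

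For $M=N\times P$, the bordism in (B) is of this kind, with $N_0=N\times\T^n$. This proves the first assertion. If $N$ has positive scalar curvature, the product metric shows that $N\times P$ is not dihedrally rigid. Assume from now on that $N$ has no such metric.

In case (a), $N$ is spin and has nonzero $\alpha$-invariant \cite{GL,St}, so Corollary \ref{cor:obstructions}(ii) applies.

In case (b), suppose first that $\dim N\leq3$. Then $N$ is rationally essential; in dimension three this follows from geometrization. So Corollary \ref{cor:obstructions}(i) applies. Suppose next that $\dim N\geq5$. Homologous embedded oriented hypersurfaces are bordant with trivial normal bundle. So descent and the surgery theorem carry positive scalar curvature from $N\times\T^l$ to $N\times\T^{l-1}$, for $1\leq l\leq n$. Hence $N\times\T^n$ has no metric of positive scalar curvature, and the first assertion applies.
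\end{proof}

\end{document}
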